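\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\Qp}{\Q_p}\newcommand{\Zp}{\Z_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\sL}{\mathscr L}
\newcommand{\fn}{\mathfrak n}\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Iw}{\mathrm{Iw}}
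\newcommand{\BM}{\mathrm{BM}}\newcommand{\la}{\mathrm{la}}\newcommand{\sm}{\mathrm{sm}}
\newcommand{\FM}{\mathrm{FM}}\newcommand{\Eis}{\mathrm{Eis}}\newcommand{\pol}{\mathrm{pol}}
\newcommand{\Drig}{\mathbf D_{\mathrm{rig}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Hom}{Hom}

\title{The exceptional zero conjecture for $\GL(3)$ in arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_3(\A)$, not necessarily self-dual, that is Steinberg at $p$. We prove the Greenberg--Benois exceptional zero formula for each of its two $p$-adic $L$-functions, whenever the Fontaine--Mazur $\cL$-invariant in the formula is defined. The weight is arbitrary, so $\pi$ is in general non-ordinary. No condition is imposed on $p$, on the residual representation, or on the deformations of $\pi$.

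In Part 1 we express the derivative of the $p$-adic $L$-function through the eigenvariety. In Part 2 we triangulate the Galois representation along the eigenvariety, using the boundary cohomology of $\Sp_6$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $p$-adic $L$-function may vanish at a point where the complex $L$-function does not, because the Euler factor relating the two is zero there. For modular forms, Mazur, Tate and Teitelbaum \cite{MTT} predicted that the derivative then recovers the complex value, up to a local $\cL$-invariant. Greenberg and Stevens \cite{GS} proved this in weight two with Hida families. A newform of higher weight that is Steinberg at $p$ is never ordinary, and to extend their method to it one needs finite-slope families and $p$-adic Hodge theory \cite{Ste,Col}. The general conjecture is due to Greenberg \cite{Gre} in the ordinary case, and to Benois \cite{Ben} beyond it.

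Barrera Salazar, Graham and Williams \cite{BGW} obtained the first cases of this conjecture without self-duality. They treat representations of $\GL_3(\A)$ of trivial weight, the analogue of weight two, under several further hypotheses. In this article we treat all weights.

\subsection{Set-up and statement of the main results}

Fix a prime $p$ and an isomorphism $\mathbb C\cong\overline\Q_p$. Let $z$ be the tautological character of $\Qp^\times$, and let $\omega=z|z|$ be the cyclotomic character.

\begin{assumption}\label{ass}
$\pi$ is a regular algebraic cuspidal automorphic representation of $\GL_3(\A)$ of weight $\lambda=(a,0,-a)$, with $a\ge0$. Its central character is even and of finite order, and $\pi_p$ is the Steinberg representation.
\end{assumption}

Such a $\pi$ has slope $a$, so it is ordinary only if $a=0$. By work of Loeffler--Williams \cite{LW} for $a=0$, and of Dimitrakopoulou--Rockwood \cite[Thm.~A]{DR} in general, there is a unique even distribution $\sL_p^-(\pi)$ on $\Zp^\times$, of order at most $a$, such that
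\begin{equation}\label{eq:interp}
\int_{\Zp^\times}\eta^{-1}(y)y^{-j}\,d\sL_p^-(\pi)=e_\infty^-(\pi_\infty,-j)\cdot e_p^-(\pi_p\times\eta_p,-j)\cdot\frac{L^{(p)}(\pi\times\eta,-j)}{\Omega_\pi^-}
\end{equation}
for $0\le j\le a$ and all Dirichlet characters $\eta$ of $p$-power conductor with $\eta(-1)=(-1)^j$. Here $\Omega_\pi^-$ is a period, $e_\infty^-(\pi_\infty,-j)=2(2\pi i)^{j-a-1}(a-j)!$, and $e_p^-(\pi_p\times\eta_p,s)=\gamma(\hat\eta_p|\cdot|,s)^{-1}$. (The prime $p$ is odd in \cite{DR}; \S\ref{sec:Lp} constructs the distribution for every $p$.)

Put $L_p^-(\pi,s)=\int\langle y\rangle^s\,d\sL_p^-(\pi)$. As in \cite[\S5.2]{BGW}, the $p$-adic $L$-function for the right half of the critical strip is
\begin{equation}\label{eq:plus}
L_p^+(\pi,s)=\varepsilon(\pi_f^{\vee,p},0)^{-1}\langle N\rangle^{1-s}L_p^-(\pi^\vee,1-s),
\end{equation}
where $N$ is the prime-to-$p$ conductor. It has period $\Omega_\pi^+=\Omega_{\pi^\vee}^-$ and Coates--Perrin-Riou factor $e_\infty^+$ at infinity. We have $e_p^-(\pi_p,s)=(1-p^s)L(\pi_p,s)$, so $L_p^-(\pi,0)=L_p^+(\pi,1)=0$. The values $L(\pi,0)$ and $L(\pi,1)$ are non-zero, by Jacquet--Shalika and the functional equation.

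Let $V_\pi$ be the Galois representation attached to $\pi$, normalised so that $L(V_\pi,s)=L(\pi,s)$; this is $\rho_\pi(1)$ in the notation of \cite{BGW}. We will show that its $(\varphi,\Gamma)$-module at $p$ has a unique triangulation
\begin{equation}\label{eq:tri}
\Drig(V_\pi)\sim\begin{pmatrix}z^a\omega&*_1&*\\&1&*_2\\&&z^{-a}\omega^{-1}\end{pmatrix},\qquad *_1,*_2\in H^1(\cR(z^a\omega)).
\end{equation}
Cup product is a perfect pairing between the planes $\Hom_{\mathrm{cts}}(\Qp^\times,L)$ and $H^1(\cR(z^a\omega))$, and the crystalline classes are those orthogonal to $\ord_p$ (see \cite{Ben,Din}). If $*_i$ is non-crystalline, the \emph{Fontaine--Mazur $\cL$-invariant} $\cL^\FM_{\pi,i}$ is defined by
\[
(\log_p-\cL^\FM_{\pi,i}\ord_p)\cup *_i=0 .
\]

\begin{conjecture}[The exceptional zero conjecture]\label{conj}
Suppose that $*_1$ and $*_2$ are non-crystalline. Then
\begin{align}
\tfrac{d}{ds}L_p^-(\pi,s)\big|_{s=0}&=e_\infty^-(\pi_\infty,0)\cdot\cL^\FM_{\pi,1}\cdot\frac{L(\pi,0)}{\Omega_\pi^-},\tag{E$_1$}\\
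\tfrac{d}{ds}L_p^+(\pi,s)\big|_{s=1}&=-p\cdot e_\infty^+(\pi_\infty,1)\cdot\cL^\FM_{\pi,2}\cdot\frac{L(\pi,1)}{\Omega_\pi^+}.\tag{E$_2$}
\end{align}
\end{conjecture}

The closest earlier results are the following.
\begin{itemize}
\item For symmetric squares of modular forms, the conjecture is due to Rosso \cite{Ros}, under restrictions on the level and character.
\item Suppose that $a=0$, that $p\geq7$, and that $\overline V_\pi$ is irreducible and decomposed generic. Then \cite[Thm.~A]{BGW} gives one of (E$_1$) and (E$_2$), without specifying which. It gives both if $\pi$ has non-parabolic infinitesimal deformations.
\item The sequel \cite{BGW2} compares automorphic and Fontaine--Mazur $\cL$-invariants for ordinary representations of $\GL_n$, under hypotheses that include the non-abelian Leopoldt conjecture.
\end{itemize}
We know of no previous case with $a>0$ and $\pi$ not essentially self-dual. Our main result is the following.

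\begin{theoremx}\label{thmA}
Let $p$ be any prime, and let $\pi$ satisfy Assumption \ref{ass}, with any $a\ge0$. Then $\Drig(V_\pi)$ has a unique triangulation \eqref{eq:tri}. For $i=1,2$, if $*_i\neq0$, then $*_i$ is non-crystalline and \textup{(E$_i$)} holds. In particular, Conjecture \ref{conj} is true.
\end{theoremx}

\begin{remark}
We do not prove that $*_i\ne0$. This is a consequence of full local-global compatibility, and is known for essentially self-dual $\pi$. Without it the right-hand side of (E$_i$) has no meaning, and \cite{BGW} assumes throughout the stronger condition that both classes are non-crystalline. Nor do we treat the trivial zeros of non-Steinberg representations, whose $\cL$-invariants are global.
\end{remark}

\begin{remark}
Like \cite{BGW}, Part 2 uses Arthur's classification for symplectic groups \cite{Art}, and so inherits its dependence on the twisted weighted fundamental lemma. It also uses the recent papers \cite{AHTW} and \cite{LP}.
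\end{remark}

\subsection{Method of proof}

Near $\pi$, the eigenvariety is a curve, possibly singular and non-reduced, in a two-dimensional weight space. We choose a \emph{branch}: a smooth curve $C$ mapping non-trivially to it, with a point $x_\pi$ above $\pi$ and a uniformiser $\varpi$ at $x_\pi$. The weight and the $U_p$-eigenvalues define characters $\delta_1,\delta_2,\delta_3\colon\Qp^\times\to\cO(C)^\times$, which specialise to $z^a,1,z^{-a}$ at $x_\pi$. The branch also carries a Galois representation $V_C$.

\subsubsection{The automorphic side}
The character $\delta_1/\delta_2$ may be constant to first order at $x_\pi$. However, purity shows that it is not constant, so we use its leading term. Write
\begin{equation}\label{eq:psi}
\delta_1/\delta_2\equiv z^a(1+\varpi^n\psi)\pmod{\varpi^{n+1}},\qquad n\geq 1,\quad 0\ne\psi\in\Hom_{\mathrm{cts}}(\Qp^\times,L).
\end{equation}

\begin{theoremx}\label{thmB}
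The homomorphism $\psi$ is a multiple of $\log_p-\cL\ord_p$ for some $\cL\in L$, and
\[
\tfrac{d}{ds}L_p^-(\pi,s)\big|_{s=0}=e_\infty^-(\pi_\infty,0)\cdot\cL\cdot\frac{L(\pi,0)}{\Omega_\pi^-}.
\]
\end{theoremx}

Following Gehrmann--Rosso \cite{GR}, we view the family as a map from a principal series to completed cohomology. We pair it with the Eisenstein classes of \cite{LW}. The result is a family of distributions on $\mathbb P^1(\Qp)$, which are eigenvectors for $y\mapsto py$. This brings us to the situation of $\GL_2$, where we combine the method of \cite{GS,Ste} with that of Orton, Emerton and Breuil \cite{Ort,Eme,Bre}. The use of invariance under $\diag(p,1,1)$ comes from \cite[\S4]{BGW}.

\subsubsection{The Galois side}
Put $R_n=\cO(C)/\varpi^{n+1}$.

\begin{theoremx}\label{thmC}
For every $n\ge0$, the $(\varphi,\Gamma)$-module $\Drig(V_C\otimes R_n)$ has a triangulation with parameters $(\delta_1\omega,\delta_2,\delta_3\omega^{-1})$.
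\end{theoremx}

The classical points of $C$ are not expected to be dense. We therefore place the twists of $C$ in the boundary cohomology of $\Sp_6$, and show that they lie on components of the symplectic eigenvariety of full dimension. This is the degree shifting strategy of \cite{ACC} and \cite[\S9]{BGW}. McDonald \cite{McD} has carried it out in finite slope over CM fields, under residual hypotheses.

We avoid residual hypotheses in two ways. First, we replace the vanishing theorems modulo $p$ by the theorem of Lan--Pan \cite{LP}, which only asks for a generic infinitesimal character. Second, as in \cite{AHTW}, we use only the interior cohomology of the Siegel stratum. A central element of the Levi subgroup isolates the part of it that we need.

\subsection{Structure of the paper}
In \S\ref{sec:fam} we construct the family, in \S\ref{sec:Lp} we recover $\sL_p^-(\pi)$ from it, and in \S\ref{sec:ezf} we prove Theorem \ref{thmB}. In \S\ref{sec:bdy} we study the cohomology of $\Sp_6$, in \S\ref{sec:lgc} we prove Theorem \ref{thmC}, and in \S\ref{sec:end} we deduce Theorem \ref{thmA}.

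\subsection{Notation}
The field $L/\Qp$ is finite, and is enlarged when necessary. Class field theory sends $p$ to a geometric Frobenius, and $\omega$ has Sen weight $1$. We also write $\omega$ for the corresponding character $\A^\times/\Q^\times\mathbb R_{>0}\to\Zp^\times$. We write $\langle\cdot\rangle$ for the projection $\Zp^\times\to1+2p\Zp$, and $\cR(\delta)$ for the rank one $(\varphi,\Gamma)$-module of a character $\delta$ over the Robba ring. The Hecke character of a Dirichlet character $\eta$ is $\hat\eta$; if $\eta$ has $p$-power conductor, then $\hat\eta_p=\eta^{-1}$ on $\Zp^\times$.

Let $G=\GL_3$, with upper triangular Borel subgroup $B=TU$ and opposite $\overline B$. Put $t_1=\diag(p,1,1)$ and $t_2=\diag(p,p,1)$. Parabolic inductions at $p$ are unnormalised.

\part{The automorphic side}

\section{Families through $\pi$}\label{sec:fam}

\subsection{Overconvergent cohomology}
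The following applies to $G$ and, later, to $\Sp_6$. Let $X$ be the locally symmetric space of level $K^p\Iw$. For $G$ we divide by $\mathrm O(3)\mathbb R_{>0}$, so that $X$ sees the representations with even central character. If $K^p$ is not neat, we take invariants from a neat normal subgroup.

For a character $\kappa$ of $T(\Zp)$, let $A_\kappa$ be the space of locally analytic functions $f$ on $\Iw$ with $f(\bar bg)=\kappa(\bar b)f(g)$ for $\bar b\in\overline B\cap\Iw$. Let $D_\kappa$ be its dual. We identify $A_\kappa$ with a space of functions on $U(\Zp)$. Let $T^+$ be the monoid of values at $p$ of dominant cocharacters. For $t\in T^+$, put $(t^{-1}*f)(u)=f(tut^{-1})$.

Let $\mathbf T$ be the algebra generated by the spherical Hecke operators outside a finite set $S$ and the operators $U_t$, for $t\in T^+$. It acts on $H^*_{(c)}(X,D_\kappa)$ and, by transposition, on $H_*^{(\BM)}(X,A_\kappa)$. The \emph{parameter} of an eigensystem is the character $\delta$ of $T(\Qp)$ that extends $\kappa$ and sends $t\in T^+$ to the eigenvalue of $U_t$. We use two standard facts \cite{Urb,Han}.

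\begin{itemize}
\item[(S)] Fix $h$ and a strictly dominant $t\in T^+$. Over a small affinoid neighbourhood $\Omega$ of any weight, these groups have slope $\le h$ decompositions for $U_t$. The slope $\le h$ parts are computed by perfect complexes compatible with specialisation, and those for $A$ and $D$ are dual. They do not change if we use $r$-analytic functions, for large $r$.
\item[(C)] Let $\kappa$ be dominant algebraic, and let $V_\kappa\subset A_\kappa$ be the algebraic representation. The map $D_\kappa\to V_\kappa^\vee$ is an isomorphism on the slope $\le h$ parts of $H^*$ and $H_c^*$ if $\kappa$ is far from the walls in terms of $h$. For $G$, it is an isomorphism on every generalised eigenspace with $v_p(\delta(t_i))\le\kappa_i-\kappa_{i+1}$ for $i=1,2$ \cite[Thm.~4.4]{BW}.
\end{itemize}

\subsection{The eigenvariety at $\pi$}
Take for $K^p$ the level of the new vector of $\pi^p$. Let $\mathcal W$ be the space of weights $(\kappa_1,\kappa_2,\kappa_3)$ with $\kappa_1\kappa_2\kappa_3=1$. Define coordinates $k_1,k_2$ near $\lambda$ by $\kappa_i/\kappa_{i+1}=z^a\langle z\rangle^{k_i}$. The Iwahori-fixed line of $\pi_p$ has parameter $\lambda=(z^a,1,z^{-a})$, and $v_p(\lambda(t_i))=a$. So (C) applies to it.

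\begin{lemma}\label{lem:local}
Over a small polydisc $\Omega\ni\lambda$ in $\mathcal W$, the summand of $R\Gamma_c(X,D_\Omega)^{\le h}$ through $\pi$ is isomorphic to
\[
[\cO(\Omega)\xrightarrow{F}\cO(\Omega)]
\]
in degrees $2$ and $3$, with $F(\lambda)=0$. It maps isomorphically to a summand of $R\Gamma(X,D_\Omega)^{\le h}$. The function $F$ does not vanish identically on either of the lines $k_1=0$ and $k_2=0$.
\end{lemma}

\begin{proof}
By strong multiplicity one for isobaric sums, $\pi$ does not contribute to the boundary cohomology of $V_\lambda^\vee$. Its generalised eigenspace in $H^i_c(X,V_\lambda^\vee)$ is a line for $i=2,3$, and is zero otherwise. The first two assertions follow from (C) and Nakayama's lemma.

Shrink $\Omega$ so that the slopes of $U_{t_1}$ and $U_{t_2}$ on the summand are constant. Suppose that $F$ vanishes on the line $k_1=0$. Then it vanishes at $\lambda'=\lambda+m(1,1,-2)$ for a suitable integer $m>0$. Condition (C) holds at $\lambda'$, so $V_{\lambda'}^\vee$ has non-zero interior cohomology. This is impossible, because $V_{\lambda'}$ is not self-dual \cite[II.6.12]{BoW}. The other line is symmetric.
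\end{proof}

Since $F\neq0$, a Hecke operator acts in degrees $2$ and $3$ through the same element of $\cO(\Omega)/F$. A \emph{branch} is a smooth connected affinoid curve $C$, with a point $x_\pi\in C(L)$ and a non-constant map $C\to\{F=0\}$ sending $x_\pi$ to $\lambda$. Branches exist, by normalisation. We fix one, shrink it freely, and let $\varpi\in\cO(C)$ generate the ideal of $x_\pi$. By Lemma \ref{lem:local}, both $k_1$ and $k_2$ are non-constant on $C$. In particular \eqref{eq:psi} makes sense.

Let $\delta=(\delta_1,\delta_2,\delta_3)$ be the parameter on $C$, and put $\delta_{ij}=\delta_i/\delta_j$. The central character has finite order, so it is constant on $C$. Hence $\delta_1\delta_2\delta_3=1$.

The reduced eigenvariety carries a Galois determinant \cite[\S5]{JN}, and $V_\pi$ is absolutely irreducible \cite{BH}. After shrinking $C$, the determinant therefore comes from a representation $V_C$ on $\cO(C)^3$. We normalise it to specialise to $V_\pi$ at $x_\pi$. Its determinant is trivial on $G_{\Qp}$.

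\subsection{Principal series}
Let $\Pi$ be the compactly supported completed cohomology of $G$ in degree $2$, with coefficients in $L$, in the limit over all tame levels. Each $\Pi^{K^p}$ is a unitary Banach representation of $G(\Qp)$. Let $I(\delta)$ be the locally analytic induction of $\delta$ from $\overline B(\Qp)$, and let $I^\sm(\chi)$ denote smooth induction. Extension by zero embeds $A_\kappa$ in $I(\delta)$.

\begin{lemma}\label{lem:KS}
Let $R$ be a finite local $L$-algebra, and let $\delta\colon T(\Qp)\to R^\times$ be trivial on the centre. Continuous $R[G(\Qp)]$-linear maps $I(\delta)\to\Pi^{K^p}\otimes R$ correspond to eigenclasses of parameter $\delta$ in $H^2_c(X,D_\kappa)$.
\end{lemma}

\begin{proof}
By Borel--Serre, $H^i_c$ vanishes for $i<2$, with any coefficients. Hence $H^2_c(X,D_\kappa)$ is the space of continuous $\Iw$-equivariant maps $A_\kappa\to\Pi^{K^p}\otimes R$. By \cite[Thm.~2.5]{KS}, $I(\delta)$ is the quotient of the compact induction of $A_\kappa$ by the images of the operators $U_t-\delta(t)$; see also \cite[Thm.~3.4]{GR}.
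\end{proof}

The differential in Lemma \ref{lem:local} vanishes over $R_n$. So a generator of $H^2$ gives a map
\begin{equation}\label{eq:Phi}
\Phi\colon I(\delta\bmod\varpi^{n+1})\longrightarrow\Pi^{K^p}\otimes R_n .
\end{equation}
It is an eigenvector for the spherical Hecke operators. Its reduction $\Phi_0$ modulo $\varpi$ extends the classical map $V_\lambda\otimes I^\sm(1)\twoheadrightarrow V_\lambda\otimes\pi_p\hookrightarrow\Pi^{K^p}$.

We will use the following model of $I(\delta)$. For $g\in G(\Qp)$, let $r$ be the first row of $g$, and let $q$ be the last column of $g^{-1}$. The elements of $I(\delta)$ are the functions $\delta_2(\det g)F(r,q)$, where $F$ is locally analytic on $\{r\ne0,\ q\ne0,\ rq=0\}$ and
\[
F(ur,vq)=\delta_{12}(u)\delta_{23}(v)F(r,q).
\]
The action is $(gF)(r,q)=\delta_2(\det g)F(rg,g^{-1}q)$. The subspace $V_\lambda\subset I(\lambda)$ consists of the polynomials of bidegree $(a,a)$.

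\section{$p$-adic $L$-functions via completed cohomology}\label{sec:Lp}

To identify a constant at infinity, we will apply our construction to a second representation. In this section, $(\pi,\chi)$ is therefore of one of two kinds:
\begin{itemize}
\item $\pi$ satisfies Assumption \ref{ass}, and $\chi=1$;
\item $\pi$ is the adjoint lift of a non-CM, $p$-ordinary newform of weight $a+2$ and level prime to $p$, and $\chi$ is its unramified refinement for which $\lambda\chi$ is unit-valued.
\end{itemize}
In both cases $\pi_p$ is a quotient of $I^\sm(\chi)$. By (C) and Lemma \ref{lem:KS}, the classical map given by the new vector of $\pi^p$ extends to $\Phi_0\colon I(\lambda\chi)\to\Pi^{K^p}$.

\subsection{Eisenstein classes}
Embed $H=\GL_2$ in $G$ by
\[
\iota\begin{pmatrix}b_1&b_2\\b_3&b_4\end{pmatrix}=\begin{pmatrix}b_1&&b_2\\&1&\\b_3&&b_4\end{pmatrix}.
\]
This is conjugate to the embedding of \cite{LW} by a signed permutation matrix. Let $N_H$ be the group of upper unipotent matrices in $H(\Zp)$, and let $K_m\subset H(\Zp)$ be the preimage of $N_H$ modulo $p^m$. Let $Y_m$ be the locally symmetric space for $H$ of level $K_m$ at $p$, formed by dividing by $\mathrm{SO}(2)$ only. It is the product of a modular curve with $\mathbb R_{>0}$, and $\iota$ induces proper maps from it to the spaces for $G$.

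Fix $c>1$ prime to $6p$. Let $\Psi$ be an integral Schwartz function on $\A_f^2$ that vanishes at $0$ and is spherical at the primes dividing $c$. It has smoothed Betti--Eisenstein classes ${}_c\Eis^j_\Psi$ in $H^1$, with coefficients in $\mathrm{Sym}^j\otimes\det^{-j}$; for $j=0$ they come from Siegel units. Let $\Psi_m$ be the indicator function of $p^m\Zp\times(1+p^m\Zp)$. We use three properties, due to Beilinson, Kato and Kings and recalled in \cite[\S5]{LW}.
\begin{itemize}
\item[(a)] The classes are integral, linear in $\Psi$, and $H(\Qp)$-equivariant. In particular they are compatible with traces.
\item[(b)] Let $v$ be the highest weight vector. Then ${}_c\Eis^j_{\Psi^p\Psi_m}$ is the limit, as $m'\to\infty$, of the traces of ${}_c\Eis^0_{\Psi^p\Psi_{m'}}\cup(v\bmod p^{m'})$.
\item[(c)] We have ${}_c\Eis^j_\Psi=(c^2-c^{-j}[c]_H^{-1})\Eis^j_\Psi$. Here $[c]_H$ is the scalar $c$ at all primes not dividing $c$, and $\Eis^j_\Psi$ is the class of a holomorphic Eisenstein series of weight $j+2$.
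\end{itemize}

Let $\one_m\in H^0(Y_m,\Z)$ be the indicator function of the components on which $\omega\circ\det\equiv1\pmod{p^m}$. Put $E_m={}_c\Eis^0_{\Psi^p\Psi_m}\cup\one_m$. By (a), the $E_m$ are compatible with traces.

Let $v\in\Pi^{\iota(N_H)}$ be integral. Modulo $p^s$, it is fixed by an open subgroup containing $\iota(K_m)$, for large $m$. Since $H^i_c=0$ for $i<2$, it descends to that level. The Poincar\'e pairing $\langle\iota^*v,E_m\rangle\in\cO_L/p^s$ is then independent of $m$. In the limit over $s$ we obtain a functional
\[
\cE_{\Psi^p}\colon\Pi^{\iota(N_H)}\longrightarrow L,
\]
which is bounded at each tame level. Let $U_H=\sum_{b\bmod p}\iota\left(\begin{smallmatrix}p&b\\&1\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:U}
We have $\cE_{\Psi^p}\circ U_H=\cE_{\Psi^p}$.
\end{lemma}

\begin{proof}
At level $K_m$, the transpose of $U_H$ is $\sum_{b\bmod p}\left(\begin{smallmatrix}1&\\p^mb&1\end{smallmatrix}\right)\left(\begin{smallmatrix}p^{-1}&\\&1\end{smallmatrix}\right)$. This operator fixes $\Psi_m$. Each of its terms fixes $\one_m$, because $\omega(p)=1$. So it fixes $E_m$, by (a).
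\end{proof}

\subsection{Distributions on the projective line}
Choose a Dirichlet character $\xi$ of conductor prime to $p$ and of odd prime order different from $p$, with $\xi(p)\ne1$. Choose $c\equiv1\pmod{4p}$, prime to $6N$ and to the conductor of $\xi$, with $\xi(c)\neq1$. Then
\[
\sigma_c=c^2-\xi(c)[c]
\]
is a unit of $\cO_L[\![\Zp^\times]\!]$.

We take the tame test data of \cite[\S6.2]{BGW}. These are finitely many pairs $(\varphi_i^p,\Psi_i^p)$, with $\varphi_i^p\in\pi_f^p$ and with $\Psi_i^p$ of central character $\hat\xi$ on the units. By \cite{JPSS}, they can be chosen so that their prime-to-$p$ Rankin--Selberg integrals add up to the product of the local $L$-factors, identically in the unramified twists. Write $\varphi_i^p$ as the image of the new vector under $g_i\in L[G(\A_f^p)]$, and put $\cE=\sum_i\cE_{\Psi_i^p}\circ g_i$.

Let $\Phi$ be either $\Phi_0$ or the map \eqref{eq:Phi}, and let $\delta$ be its parameter. Let $f$ be a locally analytic function on $\Qp^2\smallsetminus\{0\}$ that is homogeneous of degree $\delta_{12}$. We identify $f$ with the function $y\mapsto f(1,y)$. Define $F_f\in I(\delta)$ by
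\[
F_f(r,q)=f(r_1,r_2)\cdot\delta_{23}(q_3)\,(q_2/q_3)^a\cdot\one_{\Zp^2}(q_1/q_3,q_2/q_3),
\]
with $F_f=0$ where $q_3=0$. An element of $\iota(N_H)$ changes only $r_3$ and $q_1$, and adds an integer to $q_1/q_3$. So it fixes $F_f$, and we may put
\[
\mu(f)=\cE(\Phi(F_f)).
\]
We write $\mu_0$ for the distribution attached to $\Phi_0$. Let $(\tau f)(r_1,r_2)=f(pr_1,r_2)$.

\begin{lemma}\label{lem:mu}
We have $\mu(f)=\delta_2(p)\mu(\tau f)$. The restriction of $\mu_0$ to $\Zp$ has order at most $v_p(\delta_1(p))$.
\end{lemma}

\begin{proof}
The element $t_1$ replaces $f$ by $\delta_2(p)\tau f$, and restricts $q_1/q_3$ to $p\Zp$. Hence $U_HF_f=\delta_2(p)F_{\tau f}$, and the first assertion follows from Lemma \ref{lem:U}.

For $f$ supported on $\Zp$, this identity reads $F_{f(y/p^m)}=\delta_1(p)^{-m}U_H^mF_f$. The unipotent matrix with $(1,2)$-entry $b\in\Zp$ sends $F_f$ to $F_{f(y+b)}$. Since $\Pi$ is unitary, we obtain
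\[
\big|\mu_0\big(f((y-b)/p^m)\big)\big|\ll|\delta_1(p)|^{-m},
\]
uniformly for $f$ in the unit ball of the analytic functions on $\Zp$.
\end{proof}

\subsection{Comparison with the $p$-adic $L$-function}

\begin{proposition}\label{prop:interp}
Let $\pi$ satisfy Assumption \ref{ass}. There is a constant $\Theta\ne0$ such that
\[
\mu_0(y^a f\one_{\Zp^\times})=\Theta\int f\,d(\sigma_c\sL_p^-(\pi))
\]
for all even locally analytic functions $f$ on $\Zp^\times$, and
\[
\mu_0(y^a\one_{\Zp})=\Theta\,\sigma_c(1)\,e_\infty^-(\pi_\infty,0)\,\frac{L(\pi,0)}{\Omega_\pi^-}\ \neq\ 0.
\]
\end{proposition}

\begin{proof}
At first we allow both kinds of $(\pi,\chi)$. Let $\eta(-1)=(-1)^j$, with $0\le j\le a$. Let $\phi$ be a Schwartz function on $\Qp$ with $\phi(uy)=\eta^{-1}(u)\phi(y)$ for $u\in\Zp^\times$.

\emph{Step 1: a classical pairing.} We have $F_{y^{a-j}\phi}=v_j\otimes F_\phi^\sm$. Here $v_j=r_1^jr_2^{a-j}q_2^a\in V_\lambda$, and $F^\sm_\phi\in I^\sm(\chi)$ is supported on the big cell, with
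\[
F_\phi^\sm(u)=\phi(u_{12})\,\one_{\Zp}(u_{13}-u_{12}u_{23})\,\one_{\Zp}(u_{23})\qquad(u\in U(\Qp)).
\]
The vector $v_j$ is a highest weight vector of a copy of $\mathrm{Sym}^j$ in $V_\lambda|_H$. Let $\varphi\in H^2_c(V_\lambda^\vee)$ be the classical class given by $F_\phi^\sm$ and the tame data. By (b) and the adjunction of restriction and trace, $\mu_0(y^{a-j}\phi)$ is the pairing of $\iota^*\varphi$, through this copy of $\mathrm{Sym}^j$, with
\[
{}_c\Eis^j_{\Psi^p\Psi_m}\cup|\det|^{-j}\one_m
\]
for large $m$, summed over the tame data.

\emph{Step 2: unfolding.} Expand $\one_m$ in Dirichlet characters, and $\Psi_m$ in characters of the centre. By orthogonality for the diagonal torus of $H(\Zp)$, only the Eisenstein series in the normalised principal series
\[
\hat\eta|\cdot|^{-j-1/2}\times\hat\xi|\cdot|^{1/2}
\]
contributes. By (c), smoothing multiplies it by $\sigma_c(\eta^{-1}y^{-j})$. The pairing is now a Rankin--Selberg integral, which unfolds as in \cite[\S7]{LW} and \cite[\S8]{DR}.

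The integral at infinity is non-zero, by \cite{KaS,Sun}. Once a generator of the relative Lie algebra cohomology is fixed, it depends only on $a$ and $j$. The finite primes other than $p$ contribute $L^{(p)}(\pi\times\eta,-j)L^{(p)}(\pi\times\xi,1)$. The second factor is non-zero, by Jacquet--Shalika.

Let $W$ be the Whittaker function of $F_\phi^\sm$. For large $m$, the local functional equation for $\GL_3\times\GL_1$ converts the integral at $p$, normalised by the volume of the level, into
\begin{equation}\label{eq:torus}
\gamma(\pi_p\times\hat\xi_p,1)^{-1}\iint W(\diag(u,1,v^{-1}))\,\hat\eta_p(u)|u|^{-j-1}\,\hat\xi_p(v)^{-1}|v|^{-1}\,d^\times u\,d^\times v .
\end{equation}
This is \cite[Thm.~8.4]{LW}, in the form used in \cite[\S6.5]{BGW}. The integral is defined by analytic continuation. We have omitted a constant independent of $\eta$, $j$ and $\phi$, and a sign depending only on $j$.

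Up to a fixed scalar, $W$ is the Jacquet integral of $F_\phi^\sm$. Therefore
\[
W(\diag(u,1,v^{-1}))=\chi_1(u)\chi_3(v)^{-1}|uv|^2\,\hat\phi(u)\,\one_{\Zp}(v).
\]
So the double integral in \eqref{eq:torus} is a product of two Tate integrals. The integral over $v$ and the $\gamma$-factor are finite and non-zero, by our choice of $\xi$. We conclude that
\begin{equation}\label{eq:tate}
\mu_0(y^{a-j}\phi)=\Theta'\,\tilde e_j\,\sigma_c(\eta^{-1}y^{-j})\,L^{(p)}(\pi\times\eta,-j)\int\hat\phi(u)\,\hat\eta_p\chi_1(u)\,|u|^{1-j}\,d^\times u .
\end{equation}
Here $\Theta'\ne0$ is independent of $\eta$, $j$ and $\phi$, and $\tilde e_j\neq0$ depends only on $a$ and $j$. In particular $\tilde e_j$ does not depend on $\pi$ or on $p$.

For $\phi=\eta^{-1}\one_{\Zp^\times}$, Tate's functional equation evaluates the integral in \eqref{eq:tate} as $\gamma(\hat\eta_p\chi_1|\cdot|,-j)^{-1}$, up to a sign that we absorb into $\tilde e_j$ and that is trivial for $j=0$. This is the factor $e_p^-$. For $\chi=\eta=1$, $j=0$ and $\phi=\one_{\Zp}$, the integral is $(1-p^{-1})^{-1}=L(\pi_p,0)$.

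\emph{Step 3: the constants $\tilde e_j$.} We use the device of \cite[\S9.5]{LW}. Choose a pair $(\pi',\chi')$ of the second kind at some prime $p'$. Such pairs exist: raise the level of a CM form of weight $a+2$ that is ordinary at a large prime $p'$. Note that $\pi'_\infty\cong\pi_\infty$.

By Lemma \ref{lem:mu}, $f\mapsto\mu_0(y^af\one_{\Z_{p'}^\times})$ is a bounded measure for $\pi'$. By \eqref{eq:tate} for $j=0$, its even part is a non-zero multiple of $\sigma_c\sL^-_{p'}(\pi')$, where $\sL^-_{p'}(\pi')$ is the measure of \cite{LW}. That measure satisfies \eqref{eq:interp} for all $j$, and the values $L(\pi'\times\eta,-j)$ are non-zero. Comparing with \eqref{eq:tate} gives
\[
\tilde e_j/\tilde e_0=e_\infty^-(\pi_\infty,-j)/e_\infty^-(\pi_\infty,0).
\]

\emph{Step 4: conclusion.} Return to $\pi$ as in Assumption \ref{ass}. By Lemma \ref{lem:mu}, the distribution $f\mapsto\mu_0(y^af\one_{\Zp^\times})$ has order at most $a$. By Steps 2 and 3, its values at the characters $\eta^{-1}y^{-j}$ are $\Theta\sigma_c(\eta^{-1}y^{-j})$ times those prescribed in \eqref{eq:interp}, for a constant $\Theta\neq0$. The first formula follows from the uniqueness theorem of Amice--V\'elu and Vi\v sik. (As $\sigma_c$ is a unit, this also proves that $\sL_p^-(\pi)$ exists.) The second formula is \eqref{eq:tate} with $\phi=\one_{\Zp}$.
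\end{proof}

\section{The automorphic exceptional zero formula}\label{sec:ezf}

Let $n$ and $\psi$ be as in \eqref{eq:psi}, and let $\Phi$ be as in \eqref{eq:Phi}. Modulo $\varpi^n$ we have $\delta_{12}=z^a$. So $I(\delta\bmod\varpi^n)$ has a subrepresentation $I^\pol$, consisting of the functions that are polynomial in $r$ for each fixed $q$. It is the space of locally analytic sections of a vector bundle on $\mathbb P^2(\Qp)$. Hence $I^\pol/\varpi$ is the analogous subspace $I_0^\pol\subset I(\lambda)$.

\begin{lemma}\label{lem:pol}
The map $\Phi\bmod\varpi^n$ vanishes on $I^\pol$.
\end{lemma}

\begin{proof}
Suppose not. The leading term of $\Phi|_{I^\pol}$ in $\varpi$ is then a non-zero continuous equivariant map $\Phi'\colon I_0^\pol\to\Pi^{K^p}$. Its image lies in the eigenspace of $\pi$ for the spherical Hecke operators.

The $V_\lambda$-locally algebraic vectors of that eigenspace form a sum of copies of $V_\lambda\otimes\pi_p$. The Steinberg representation is not a constituent of $C^\infty(\mathbb P^2(\Qp))$. So $\Phi'$ kills $V_\lambda\otimes C^\infty(\mathbb P^2(\Qp))\subset I_0^\pol$.

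Fix a monomial $P(r_1,r_2)$ of degree $a$, and consider the $\Pi$-valued distribution on $\Zp^2$ given by
\[
Q\longmapsto\Phi'\big(P(r_1,r_2)\,q_3^a\,Q(q_1/q_3,q_2/q_3)\big).
\]
The element $t_2$ replaces $Q$ by $p^aQ(\cdot/p)$. The unipotent matrices with integral entries in positions $(1,3)$ and $(2,3)$ translate $Q$, and fix $P$. By unitarity, the distribution has order at most $a$. It vanishes on locally polynomial functions of total degree at most $a$, by the previous paragraph.

Now subtract from $Q$ its Taylor polynomials of degree $a$ on the balls of radius $p^{-m}$. The value at $Q$ is then seen to be $O(p^{am}p^{-(a+1)m})$ for all large $m$, so it is zero. The translates of these functions span $I_0^\pol$. Hence $\Phi'=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We work over $R_n$. Consider the homogeneous function
\[
f(r_1,r_2)=\begin{cases}\delta_{12}(r_1)\,(r_2/r_1)^a&\text{if }|r_2|\le|r_1|,\\ \delta_{12}(r_2)&\text{if }|r_2|>|r_1|.\end{cases}
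\]
Modulo $\varpi^n$ it equals $r_2^a$, so $F_f$ reduces to an element of $I^\pol$. By Lemma \ref{lem:pol}, $\mu(f)\in\varpi^nR_n$. Since $\delta_2(p)\equiv1\pmod\varpi$, Lemma \ref{lem:mu} gives $\mu(\tau f-f)=0$. On the other hand, \eqref{eq:psi} gives
\[
(\tau f-f)(y)=\varpi^n\big(\psi(p)\,y^a\one_{p\Zp}+\psi(y)\,y^a\one_{\Zp^\times}\big).
\]
At $x_\pi$ we have $\tau(y^a\one_{\Zp})=y^a\one_{p\Zp}$, so $\mu_0$ takes the same value on $y^a\one_{\Zp}$ and $y^a\one_{p\Zp}$. Therefore
\begin{equation}\label{eq:key}
\psi(p)\,\mu_0(y^a\one_{\Zp})+\mu_0(y^a\psi\one_{\Zp^\times})=0 .
\end{equation}

By Proposition \ref{prop:interp}, $\mu_0(y^a\one_{\Zp})\ne0$. So $\psi$ is not a multiple of $\ord_p$, and we may rescale it to be $\log_p-\cL\ord_p$. Then \eqref{eq:key} reads
\[
\mu_0(y^a\log_p(y)\one_{\Zp^\times})=\cL\,\mu_0(y^a\one_{\Zp}).
\]
Since $L_p^-(\pi,0)=0$, Proposition \ref{prop:interp} shows that the left-hand side is $\Theta\sigma_c(1)\frac{d}{ds}L_p^-(\pi,s)|_{s=0}$. The same proposition evaluates the right-hand side. Dividing by $\Theta\sigma_c(1)$ gives the theorem.
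\end{proof}

\part{Local-global compatibility and Fontaine--Mazur $\cL$-invariants}

\section{Vanishing results and boundary cohomology}\label{sec:bdy}

\subsection{Notation and conventions}
Let $\wt G=\Sp_6$, with Siegel parabolic $P=MN$, and identify $M$ with $G$. (From now on $N$ denotes this unipotent group.) Let $e_1,e_2,e_3$ be the standard characters of $T$. The roots in $N$ are the $e_i+e_j$.

We choose the Borel subgroup $\wt B=T\wt U$ whose half-sum of positive roots is $\wt\rho=(3,-1,-2)$. It meets $M$ in $B$. The positive roots in $N$ are $2e_1$, $e_1+e_2$ and $e_1+e_3$, and their sum is
\[
\beta=(4,1,1).
\]
Let $\wt X$ be the locally symmetric space for $\wt G$, of real dimension $12$. Its level is the Iwahori subgroup of $\wt B$ at $p$, and a neat principal congruence subgroup away from $p$. We give $X$ the induced tame level, which we take to be contained in the level of \S\ref{sec:fam}. The Hecke algebra $\wt{\mathbf T}$ maps to $\mathbf T$ by the unnormalised Satake transform and by $U_t\mapsto U_t$.

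For a weight $\wt\kappa$, the module $A_{\wt\kappa}$ has infinitesimal character $\nu=d\wt\kappa+\wt\rho$. We call $\nu=(\nu_1,\nu_2,\nu_3)$ \emph{good} if $\pm\nu_i\pm\nu_j\notin\{1,2\}$ for all $i,j$ and all signs.

\subsection{Vanishing results}
Let $\wt H^i$ be the completed cohomology of $\wt G$, with coefficients in $L$. The next result is the case of Lan--Pan's theorem \cite{LP} that we need. We include its deduction from Kodaira vanishing, in order to have the regularity condition in explicit form.

\begin{proposition}[Lan--Pan]\label{prop:LP}
If $\nu$ is good, there is an element $\Delta$ of the centre $Z(\wt{\mathfrak g})$ of the enveloping algebra such that $\Delta(\nu)\ne0$ and $\Delta$ kills $\wt H^{i,\la}$ for all $i<6$.
\end{proposition}

\begin{proof}
Restriction to a connected component is surjective on completed cohomology, so we may work with the Siegel Shimura variety. Let $\mathscr S$ be its toroidal compactification over $\mathbb C_p$, at infinite level at $p$. Let $\cO^\la$ be the sheaf of locally analytic functions on $\mathscr S$, and let $\underline\omega$ be the Hodge line bundle. There are two inputs.
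\begin{itemize}
\item We have $H^i(\mathscr S,\cO^\la)=\wt H^{i,\la}\widehat\otimes\,\mathbb C_p$, and $\cO^\la$ is killed by the bundle of nilradicals on the Hodge--Tate flag variety \cite{RC}.
\item We have $H^i(\mathscr S,\cO^\la\otimes\underline\omega^{-1})=0$ for $i<6$. This is Bhatt's Kodaira vanishing theorem, in the form of \cite[\S2]{LP}, after passing to derived locally analytic vectors.
\end{itemize}
By the first, the centre $Z(\mathfrak m)$ for the Levi subgroup acts on $\cO^\la$, linearly over the flag variety, and $Z(\wt{\mathfrak g})$ acts through it. Let $\mathcal V$ be the equivariant bundle attached to a representation of the Levi subgroup. View $Q\in Z(\wt{\mathfrak g})$ as a polynomial in $\nu$. By Kostant's theorem \cite{Kos}, the diagonal action of $Q$ on $\cO^\la\otimes\mathcal V$ satisfies
\[
\prod_\theta\big(Q-Q(\nu+\theta)\big)=0 .
\]
Here $\theta$ runs over the weights of $\mathcal V$, with multiplicity. The coefficients of this polynomial in $Q$ lie in $Z(\mathfrak m)$, and act on the first factor.

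Let $E$ be the irreducible representation of $\wt G$ of extreme weight $(1,1,1)$. Its weights have entries in $\{0,\pm1\}$. The sheaf $\mathcal G=\cO^\la\otimes\underline\omega^{-1}\otimes E$ has no cohomology below degree $6$, and it surjects onto $\cO^\la$. The kernel is filtered by sheaves $\cO^\la\otimes\mathcal V$. All their weights $\theta$ are non-zero, with entries in $\{0,\pm1,\pm2\}$.

The product of the operators above kills this kernel. Hence the endomorphism $\prod_\theta(Q(\nu)-Q(\nu+\theta))\in Z(\mathfrak m)$ of $\cO^\la$ factors through $\mathcal G$, and so kills $H^i(\mathscr S,\cO^\la)$ for $i<6$. Let $\Delta$ be its norm to $Z(\wt{\mathfrak g})$. If $\nu$ is good, no two Weyl conjugates of $\nu$ differ by such a $\theta$. Since invariant polynomials separate Weyl orbits, we can choose $Q$ with $\Delta(\nu)\ne0$.
\end{proof}

\begin{corollary}\label{cor:van}
Let $\wt\Omega$ be a polydisc as in \textup{(S)}, and let $\wt\kappa\in\wt\Omega$ have good infinitesimal character. After localising at $\wt\kappa$, the module $H_5(\wt X,A_{\wt\Omega})^{\le h}$ is zero, and $H_6^\BM(\wt X,A_{\wt\Omega})^{\le h}$ is torsion-free.
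\end{corollary}

\begin{proof}
Let $\mathcal D$ be the distribution algebra of the Iwahori subgroup. The chain complex of $\wt X$ with coefficients in $\mathcal D$ is finite free. Its $i$-th homology is the dual of $\wt H^{i,\la}$, by \cite{ST}. The Tor and Ext spectral sequences over $\mathcal D$ show that, for $i<6$, a power of $\Delta$ kills both $H_i(\wt X,A_{\wt\kappa})$ and $H^i(\wt X,A_{\wt\kappa})=H^\BM_{12-i}(\wt X,A_{\wt\kappa})$. (Duality does not affect infinitesimal characters, since $-1$ is in the Weyl group.)

But $\Delta$ acts on $A_{\wt\kappa}$ by a non-zero scalar, so these groups vanish. The localised perfect complexes are therefore represented by free modules in degrees $\ge6$ for homology, and in degrees $\le6$ for Borel--Moore homology.
\end{proof}

\subsection{The degree shifting argument}
Fix $s_0\in2\Zp\smallsetminus\Q$, and put $\wt\kappa_0=\lambda\langle\det\rangle^{s_0}\beta^{-1}$. Fix a strictly dominant $t$ for $\wt G$, which is then strictly dominant for $G$, and take $h\ge v_p(\lambda(t))$. Let $\ell\ne p$ be a prime congruent to $1$ modulo the tame level, and add it to $S$. We write $A^G$ for the modules of \S\ref{sec:fam} attached to $G$.

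\begin{proposition}\label{prop:shift}
Let $\wt\Omega$ be a small enough polydisc around $\wt\kappa_0$. Then the image of
\[
H_2(X,A^G_{\wt\Omega\beta})^{\le h}\longrightarrow H_2^\BM(X,A^G_{\wt\Omega\beta})^{\le h}
\]
is a subquotient of $H_5(\partial\wt X,A_{\wt\Omega})^{\le h}$, as a module over $\wt{\mathbf T}\otimes\cO(\wt\Omega)$. Here $\partial\wt X$ is the Borel--Serre boundary.
\end{proposition}

\begin{proof}
Write $A=A_{\wt\Omega}$, and let $\wt\kappa$ be the universal weight. The Siegel stratum is open in $\partial\wt X$. Let $Y$ be the union of those of its components whose tame coordinate lies in $P(\A_f^p)$. It is stable under $\wt{\mathbf T}$, and the natural map factors as
\[
H_5(Y,A)\to H_5(\partial\wt X,A)\to H_5^\BM(Y,A).
\]
So it suffices to exhibit $H_{*-3}(X,A^G_{\wt\Omega\beta})^{\le h}$ as a direct summand of $H_*(Y,A)^{\le h}$, and compatibly for Borel--Moore homology. The argument below applies to both theories.

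\emph{Step 1: Bruhat decomposition.} We have $Y=\bigsqcup_wY_w$, indexed by $P(\Qp)\backslash\wt G(\Qp)/\Iw$. Choose Weyl representatives with $w\wt Bw^{-1}\cap M=B$. Then $Y_w$ is the space for $P$ whose level at $p$ is $P_0=P\cap w\Iw w^{-1}$.

For $u\in\wt U(\Zp)$, the point $Pwut$ lies in the Bruhat cell of $w$, so its reduction modulo $p$ lies in the closure of that cell. Hence $U_t$ is triangular for the Bruhat order. The reduction stays in the cell exactly for the cosets $ut\Iw$ that have a representative $u\in w^{-1}Pw$. So the diagonal block at $w$ is the Hecke operator of $wtw^{-1}$ on $Y_w$. In the next two steps we fix $w$, and replace $\wt B$, $\wt\kappa$ and $t$ by their $w$-conjugates.

\emph{Step 2: transverse directions.} Let $A^{(k)}\subset A$ consist of the functions vanishing to order at least $k$ along $\wt U(\Zp)\cap P$, which is the $P_0$-orbit of the base point of the flag variety. It is stable under $P_0$ and $t^{-1}$.

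On the $r$-analytic functions in $A^{(k)}$, the operator $t^{-m}$ has norm at most $p^{-k(m-r)}$ for $m\geq r$. So $A^{(k)}$ has no homology of slope $\le h$ if $k>h$. We may therefore replace $A$ by a quotient that has a finite filtration, with graded pieces $\cF_k=A^{(k)}/A^{(k+1)}$.

The module $\cF_k$ is induced to $P_0$ from $E_k$, the twist by $\wt\kappa$ of the $k$-th symmetric power of the conormal space at the base point. Since $N$ is abelian, it acts trivially on $\wt{\mathfrak g}/\mathfrak p$, and hence its intersection with the stabiliser acts trivially on $E_k$. A scalar $\gamma\in M(\Zp)$ acts on $E_k$ by $\wt\kappa(\gamma)\gamma^{2k}$.

\emph{Step 3: the fibres.} Write $P_0=M_0N_0$, where $M_0$ is the Iwahori subgroup of $G$. Split $N_0=N_0^+\times N_0^-$ according to the signs of the roots, and let $d$ be the rank of $N_0^+$. The space $Y_w$ is a torus bundle over $X$, so there is a spectral sequence
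\begin{equation}\label{eq:HS}
H_i\big(X,H_j(N_0,\cF_k)\big)\Longrightarrow H_{i+j}(Y_w,\cF_k).
\end{equation}
It is Hecke-equivariant through the Satake transform (compare \cite[\S\S3--4]{NT}), and $H_j(N_0,-)$ is computed by a Koszul complex.

We can view $\cF_k$ as the space of locally analytic $E_k$-valued functions on $U(\Zp)\times N_0^+$, with $N_0^+$ acting by translation. On locally analytic functions on $\Zp$, the difference operator is surjective, and its kernel is the constants. Moreover $N_0^+$-invariant functions are $N_0$-invariant, because $U$ normalises $N_0^+$. Hence
\begin{equation}\label{eq:fibre}
H_j(N_0,\cF_k)=\wedge^dN_0^+\otimes\wedge^{j-d}N_0^-\otimes\cF_k^{N_0}.
\end{equation}
This vanishes for $j<d$, and a scalar $\gamma$ acts on it by $\wt\kappa(\gamma)\gamma^{2(j+k)}$.

\emph{Step 4: the centre of $M$.} Let $\gamma$ be the scalar $\ell\in M(\Q)$. Its component at $\ell$ contracts $N(\Z_\ell)$. So right translation by the inverse of that component is a finite covering $\zeta\colon Y\to Y$. It preserves each $Y_w$ and commutes with $\wt{\mathbf T}$. Since $\gamma$ is rational and central in $M$, the map $\zeta$ covers the identity of $X$, and acts on \eqref{eq:HS} through the action of $\gamma$ on \eqref{eq:fibre}.

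Thus $\zeta$ acts on the term indexed by $(w,j,k)$ by $(w\wt\kappa)(\gamma)\ell^{2(j+k)}$. Put $\zeta_0=\wt\kappa(\gamma)\ell^6$. For $w=1$ we have $d=3$, so the eigenvalue $\zeta_0$ occurs only for $(j,k)=(3,0)$. For $w\neq1$, the eigenvalue at $\wt\kappa_0$ is a power of $\ell$ times $\langle\ell\rangle^{\epsilon s_0}$, with $\epsilon\in\{1,-1,-3\}$, whereas $\epsilon=3$ for $\zeta_0$. These are different, because $s_0\notin\Q$.

Shrink $\wt\Omega$ so that the finitely many other eigenvalues differ from $\zeta_0$ by units. The generalised $\zeta_0$-eigenspace of $H_*(Y,A)^{\le h}$ is then a direct summand. It is equal to $H_{*-3}(X,H_3(N_0,\cF_0))^{\le h}$, formed for $w=1$.

\emph{Step 5: the surviving term.} We have $\cF_0^{N_0}=A^G_{\wt\kappa}$. Let $\fn$ and $\fn^-$ be the Lie algebras of $N_0$ and $N_0^-$. Cap product gives an $M_0$-equivariant surjection
\[
\wedge^3\fn\otimes A^G_{\wt\kappa}\longrightarrow H_3(N_0,\cF_0).
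\]
The source is induced from $\wedge^3\fn\otimes\wt\kappa$. We claim that the map factors through the induction of $\wedge^3(\fn/\fn^-)\otimes\wt\kappa$, which is $A^G_{\wt\kappa\beta}$.

By Poincar\'e duality for $N_0$, our map is cup product with $\wedge^3\fn^*$. The kernel of the projection to $A^G_{\wt\kappa\beta}$ is then generated, under exterior product, by the functions $\phi\colon U(\Zp)\to\fn^*$ such that $\phi(u)$ kills $\mathrm{Ad}(u^{-1})\fn^-$. Such a $\phi$ is the coboundary of the function $un\mapsto\phi(u)(n)$, which is left $N_0^-$-invariant. This proves the claim.

The resulting map $A^G_{\wt\kappa\beta}\to H_3(N_0,\cF_0)$ sends a function $f$ on $U(\Zp)$ to $[N_0^+]\otimes f$, where $[N_0^+]$ is the fundamental class. So it is bijective, by \eqref{eq:fibre}. Finally, let $t'$ be dominant for $\wt G$. On the fibres, $U_{t'}$ is the composite of transfer, conjugation by $t'^{-1}$, and corestriction. Transfer takes $[N_0^+]$ to $[t'N_0^+t'^{-1}]$, and conjugation takes this back to $[N_0^+]$. So $[N_0^+]\otimes f$ is sent to $[N_0^+]\otimes(t'^{-1}*f)$, and the operators $U_{t'}$ for $\wt G$ and $G$ correspond.
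\end{proof}

\section{Local-global compatibility at $\ell=p$}\label{sec:lgc}

We use two known results.
\begin{itemize}
\item[(L)] For a regular algebraic cuspidal representation of $\GL_m(\A)$, the associated Galois representation is de Rham at $p$. It has the expected Hodge--Tate weights and the expected semisimplified Weil--Deligne representation. This is the main theorem of \cite{AHTW}, applied after base change to a suitable imaginary quadratic field in which $p$ splits.
\item[(K)] The cohomology of a family $D$ of $(\varphi,\Gamma)$-modules is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite{KPX}. In particular, the locus of points $x$ with $H^0(D_x)\ne0$ is Zariski closed.
\end{itemize}

\subsection{Crystalline periods for $\Sp_6$}
Let $\mathscr X$ be the reduced support, over $\wt{\mathbf T}\otimes\cO(\wt\Omega)$, of the torsion-free quotient of $H_6^\BM(\wt X,A_{\wt\Omega})^{\le h}$. Each irreducible component of $\mathscr X$ is finite and surjective over $\wt\Omega$. Let $\wt\delta$ be the parameter on $\mathscr X$. The following is an application of Kisin's method \cite{Kis}.

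\begin{proposition}\label{prop:Sp}
Each $y\in\mathscr X$ has a semisimple $7$-dimensional Galois representation $W_y$, which matches its Satake parameters outside $S$ under the standard representation of the dual group. There is a non-zero map $\cR(\wt\delta_{1,y}\omega^3)\to\Drig(W_y)$.
\end{proposition}

\begin{proof}
Since $s_0\in2\Zp$, the dominant algebraic weights far from the walls are Zariski dense in $\wt\Omega$. So the points above them are Zariski dense in $\mathscr X$. Let $y$ be such a point, of weight $\wt\lambda$, and write $\wt\delta_y=\wt\lambda\chi$.

By (C) and Franke's theorem \cite{FS}, $y$ comes from an automorphic representation $\sigma$ with infinitesimal character $\wt\lambda+\wt\rho$, such that $\sigma_p$ is a constituent of $I^\sm(\chi)$. The slope is bounded, so the valuations of $\chi(\alpha^\vee(p))$ are large in absolute value for all roots $\alpha$. Hence $I^\sm(\chi)$ is irreducible, and $\sigma_p$ is unramified.

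The representation $\sigma$ is a constituent of the induction of a cuspidal representation of a Levi subgroup. Apply \cite[Thm.~1.5.2]{Art} to the symplectic factor of this subgroup; the regularity of $\wt\lambda$ forces the Arthur $\mathrm{SL}_2$ to act trivially. We find that the infinitesimal character and the unramified components of $\sigma$ transfer to those of a sum of twists of regular algebraic cuspidal representations of general linear groups (compare \cite[\S9.2]{BGW}). Let $W_y$ be the sum of their Galois representations.

By (L), $W_y$ is semistable at $p$, with Sen weights $0$ and $\pm(\wt\lambda+\wt\rho)_i$. Its Frobenius eigenvalues are $1$ and $(\chi_i(p)p^{-\wt\rho_i})^{\pm1}$. No two of these have ratio $p$, so $W_y$ is crystalline. Its largest Sen weight is $m=\wt\lambda_1+3$, so $\mathbf D_{\mathrm{cris}}(W_y)=\mathrm{Fil}^{-m}$. An eigenvector with eigenvalue $\chi_1(p)p^{-3}$ therefore gives a non-zero map to $\Drig(W_y)$ from $\cR(z^m\chi_1|\cdot|^3)=\cR(\wt\delta_{1,y}\omega^3)$.

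These representations interpolate to a pseudocharacter on $\mathscr X$ \cite[\S7.1]{Che}. By \cite[Lem.~7.8.11]{BC}, after a finite cover and a blow-up, the pseudocharacter is the trace of a locally free family that is semisimple on a dense open subset. By (K), the required map exists in every fibre of this family. It then also exists for the semisimplification of the fibre.
\end{proof}

\subsection{Crystalline periods on the branch}

\begin{proposition}\label{prop:period}
For every $x\in C$, there are non-zero maps
\[
\cR(\delta_{1,x}\omega)\to\Drig(V_x)\qquad\text{and}\qquad\Drig(V_x)\to\cR(\delta_{3,x}\omega^{-1}).
\]
\end{proposition}

\begin{proof}
The outer automorphism of $G$ that preserves $B$ and $T$ takes $C$ to a family through $\pi^\vee$. This family has parameter $(\delta_3^{-1},\delta_2^{-1},\delta_1^{-1})$ and Galois representation $V_C^\vee$, and it exchanges $k_1$ and $k_2$. So it suffices to construct the first map. By (K), it suffices to do this for infinitely many $x$.

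\emph{Case 1: $a>0$, or $k_1+k_2$ is non-constant on $C$.} For $x$ near $x_\pi$ and $s$ near $s_0$, twist $x$ by $\langle\omega\circ\det\rangle^s$. This gives an eigensystem $(x,s)$ for $G$, with parameter $\delta_x\langle\omega\rangle^s$ and Galois representation $V_x\otimes\langle\omega\rangle^s$.

As in Lemma \ref{lem:local}, the homology of $X$ near $(x_\pi,s_0)$ is concentrated in degrees $2$ and $3$, and agrees with Borel--Moore homology. In particular $H_2$ commutes with specialisation there. The eigensystem $(x,s)$ occurs in degree $2$, by Lemma \ref{lem:local}. So it lies in the support of the image considered in Proposition \ref{prop:shift}.

Hence it defines a point $y$ in the support of $H_5(\partial\wt X,A_{\wt\Omega})^{\le h}$, with
\[
\wt\delta_y=\big(\delta_{1,x}\omega^{-4},\ \delta_{2,x}\omega^{-1},\ \delta_{3,x}\omega^{-1}\big)\cdot\langle\omega\rangle^s .
\]
Its infinitesimal character satisfies
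\[
\nu_1-\nu_2=a+1+k_1(x),\qquad\nu_2-\nu_3=a+1+k_2(x),\qquad\nu_1-\nu_3=2a+2+k_1(x)+k_2(x).
\]
The first two functions of $x$ are non-constant. The third is either non-constant or equal to $2a+2\ge4$. So, for all but finitely many $x$, none of the three lies in $\{\pm1,\pm2\}$. Fix such an $x$. Each sum $\nu_i+\nu_j$ is $2s$ plus a constant, so $\nu$ is good for all but finitely many $s$.

For such $s$, Corollary \ref{cor:van} and the exact sequence
\[
H_6^\BM(\wt X,A_{\wt\Omega})\to H_5(\partial\wt X,A_{\wt\Omega})\to H_5(\wt X,A_{\wt\Omega})
\]
show that $y\in\mathscr X$. The Satake transform (see \cite[\S9.1]{BGW}) and Chebotarev's theorem give
\[
W_y^{\phantom{\vee}}\cong V'\oplus 1\oplus V'^\vee,\qquad V'=V_x^{\mathrm{ss}}\otimes\omega^{-2}\langle\omega\rangle^s .
\]
We may assume that $V_x$ is irreducible, after shrinking $C$. By Proposition \ref{prop:Sp}, $\cR(\delta_{1,x}\omega^{-1}\langle\omega\rangle^s)$ maps non-trivially to $\Drig$ of one of the three summands. Its Sen weight is then congruent modulo $\Z$ to a Sen weight of that summand. For the summands $1$ and $V'^\vee$, this can happen for only countably many $s$. Choose $s$ outside this set. Untwisting the map to $\Drig(V')$ gives the map we want.

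\emph{Case 2: $a=0$ and $k_1+k_2=0$ on $C$.} Here the weights have the form $(\kappa_1,\kappa_1^{-2},\kappa_1)$, and we can use classical points instead. The family is ordinary. So its eigensystem factors through Hida's Hecke algebra, which is finite over $\cO_L[\![T(\Zp)]\!]$ (see \cite[\S9.8]{BGW}). The image $\mathbb I\subset\cO(C)$ of this algebra is a domain. It is finite over $\cO_L[\![1+2p\Zp]\!]$, which embeds in it through $\kappa_1$. It carries a Galois determinant, by \cite{Sch}.

The irreducible curve $\operatorname{Spec}\mathbb I[1/p]$ has infinitely many points at which $\kappa_1$ has finite order. By Hida's control theorem, these are classical of trivial weight. The determinant is absolutely irreducible on a Zariski open subset containing $x_\pi$, and the classical points in this subset are cuspidal.

At such a point, (L) shows that the Sen weights are $1,0,-1$. It also shows that the Weil--Deligne representation has constituents $\delta_1|\cdot|$, $\delta_2$ and $\delta_3|\cdot|^{-1}$, of slopes $-1,0,1$. By weak admissibility, the line of slope $-1$ corresponds to a subrepresentation on which $G_{\Qp}$ acts by $\delta_1\omega$. On the absolutely irreducible locus, the existence of such a line is a Zariski closed condition. It therefore holds on all of that locus, and so at every point of $C$ near $x_\pi$.
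\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Put $D_C=\Drig(V_C)$. Represent the cohomology of $D_C\otimes(\delta_1\omega)^{-1}$ by a complex of finite projective $\cO(C)$-modules in degrees $[0,2]$. By Proposition \ref{prop:period}, the first differential is non-injective in every fibre. So its kernel is a non-zero saturated submodule. This gives a map $i\colon\cR_C(\delta_1\omega)\to D_C$ that is non-zero at $x_\pi$. Dually, we obtain $j\colon D_C\to\cR_C(\delta_3\omega^{-1})$ that is non-zero at $x_\pi$.

At $x_\pi$, the saturation of the image of $i$ is $\cR(z^{a-m}\omega)$ for some $m\ge0$. Since $\Drig(V_\pi)$ is \'etale, we have $a-m\ge0$. So $a-m+1$ is a positive Sen weight of $V_\pi$. By (L), the only one is $a+1$, and hence $m=0$. Thus $i$ is a split injection of $\cR$-modules at $x_\pi$, and therefore over $R_n$. Dually, $j$ is surjective over $R_n$.

Recall that $H^0(\cR(\theta))=0$ unless $\theta=z^{-m}$ with $m\geq0$. So there is no non-zero map $\cR(z^a\omega)\to\cR(z^{-a}\omega^{-1})$. By d\'evissage, $j\circ i=0$ over $R_n$. The quotient $\ker j/\operatorname{im}i$ has rank one. Since $\det V_C$ is trivial on $G_{\Qp}$, it is $\cR_{R_n}(\delta_1^{-1}\delta_3^{-1})=\cR_{R_n}(\delta_2)$. \qed

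\section{The Benois--Colmez--Greenberg--Stevens formula}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thmA}]
Theorem \ref{thmC} with $n=0$ gives the triangulation \eqref{eq:tri}. It is unique, because there are no non-zero maps from one graded piece to a later one.

Now let $n$ and $\psi$ be as in \eqref{eq:psi}. We use the argument of \cite{GS,Col} at order $n$. By Theorem \ref{thmC}, the class $*_1$ lifts to
\[
H^1\big(\cR_{R_n}(\delta_{12}\,\omega)\big)=H^1\big(\cR_{R_n}(z^a\omega(1+\varpi^n\psi))\big).
\]
The $L$-span of $\varpi,\dots,\varpi^{n-1}$ in $R_n=L[\varpi]/\varpi^{n+1}$ is stable under multiplication by $1+\varpi^n\psi$. Dividing by it, we see that $*_1$ lifts to $H^1(E)$, where
\[
0\to\cR(z^a\omega)\to E\to\cR(z^a\omega)\to0
\]
is the extension with class $\psi$. The connecting map of this sequence is cup product with $\psi$. Hence $\psi\cup*_1=0$. With $\cL$ as in Theorem \ref{thmB}, this says that
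\[
(\log_p-\cL\ord_p)\cup*_1=0 .
\]
Suppose that $*_1\ne0$. The pairing is perfect, so $\ord_p\cup*_1\neq0$. Thus $*_1$ is non-crystalline and $\cL^\FM_{\pi,1}=\cL$. Theorem \ref{thmB} now gives (E$_1$).

The representation $\pi^\vee$ also satisfies Assumption \ref{ass}, and $V_{\pi^\vee}=V_\pi^\vee$. Dualising \eqref{eq:tri} shows that the first extension class of $\pi^\vee$ is a non-zero multiple of $*_2$. Suppose that $*_2\ne0$. Then $*_2$ is non-crystalline, $\cL^\FM_{\pi^\vee,1}=\cL^\FM_{\pi,2}$, and (E$_1$) holds for $\pi^\vee$. We conclude as in \cite[\S6.6]{BGW}. Differentiating \eqref{eq:plus} gives
\[
\tfrac{d}{ds}L_p^+(\pi,s)\big|_{s=1}=-\varepsilon(\pi_f^{\vee,p},0)^{-1}\,e_\infty^-(\pi_\infty^\vee,0)\,\cL^\FM_{\pi,2}\,\frac{L(\pi^\vee,0)}{\Omega_\pi^+}.
\]
The complex functional equation reads
\[
e_\infty^-(\pi_\infty^\vee,0)L(\pi^\vee,0)=\varepsilon(\pi_f^\vee,0)\,e_\infty^+(\pi_\infty,1)L(\pi,1).
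\]
Since $\varepsilon(\pi_p^\vee,0)=p$, we obtain (E$_2$).
\end{proof}

\end{document}
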